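\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\diag}{diag}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}

\title{The Shapiro--Shapiro theorem for entire curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a holomorphic curve $\C\to\mathbb P^{d-1}$ with only real inflection points is real up to a projective transformation, provided that $\liminf T(r)/r=0$. The growth condition is optimal. This extends the theorems of Eremenko--Gabrielov and Mukhin--Tarasov--Varchenko to transcendental curves. We also bound the characteristic of a slowly growing curve by its ramification, with a sharp kernel that does not depend on $d$. Both results rest on an integral formula for commuting operators that can be written as iterated quasi-derivations of central elements of $U\mathfrak{gl}_d$.
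\end{abstract}

\section{Introduction}
Let $d\ge2$ and let $f=(f_1:\dots:f_d)\colon\C\to\mathbb P^{d-1}$ be an \textit{entire curve}, so that the $f_j$ are entire functions without common zeros. The curve is \textit{non-degenerate} if its Wronskian $W=\det(f_j^{(k-1)})$ does not vanish identically. The zeros of $W$, counted with multiplicity, are the \textit{inflection points} of $f$. For $d=2$ they are the critical points of the meromorphic function $f_2/f_1$, multiple poles included. We call $f$ \textit{real} if some projective transformation moves $f(\R)$ into $\R\mathbb P^{d-1}$. The growth of $f$ is measured by the characteristic
\[
T(r)=T(r,f)=\frac1{2\pi}\int_0^{2\pi}\log\|f(re^{i\theta})\|\,d\theta-\log\|f(0)\|,
\]
and its ramification by the Nevanlinna counting function $N_1(r)$ of the zeros of $W$.

B.~and M.~Shapiro conjectured that a \textit{rational} curve with only real inflection points is real. Eremenko and Gabrielov \cite{EG} proved this for $d=2$. Mukhin, Tarasov and Varchenko proved it for all $d$ \cite{MTV1}, and then for coordinates of the form $e^{a_jz}p_j(z)$ with real $a_j$ and polynomial $p_j$ \cite{MTV2}. A topological proof was found by Levinson and Purbhoo \cite{LP}. Karp and Purbhoo \cite{KP} showed in addition that the arcs between consecutive inflection points are convex, which was Eremenko's disconjugacy conjecture; see \cite{KMT} for the exponential case.

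In all these theorems the number of inflection points is finite. This leaves the question: \textit{under which growth condition is a transcendental curve with only real inflection points real?} Some condition is needed, since $e^{(1+i)z}$ has no critical points and maps $\R$ onto a spiral. One cannot simply pass to the limit in the rational case, because the Wronskian of the Taylor polynomials acquires non-real zeros. We know of no earlier answer, even for $d=2$.

Our approach is related to the work of Ikeda and Sharygin \cite{IS}. They showed that one obtains commuting operators by repeatedly applying the quasi-derivations of Gurevich, Pyatov and Saponov \cite{GPS} to central elements of $U\mathfrak{gl}_d$. The operator we use can be written in a similar form, for one generating series of central elements, the invariant measure on a conjugacy class. This operator is an average of tensor products, and its eigenvalues can be read off from \cite{KP}. It follows that $\det(f_i(t_j))$, divided by the Vandermonde determinant, is a \textit{convex combination} of explicit products over the inflection points. This holds whether or not those points are real, so we can measure how much harm each non-real point does.

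The first result answers the question above. Its main case is $a_1=\dots=a_d=0$, where $f=h$.

\begin{thm}\label{thm:real}
Let $h=(h_1:\dots:h_d)$ be an entire curve with
\[
\liminf_{r\to\infty}\frac{T(r,h)}{r}=0,
\]
and let $a_1,\dots,a_d\in\R$. Suppose that $f=(e^{a_1z}h_1:\dots:e^{a_dz}h_d)$ is non-degenerate and has only real inflection points. Then $f$ is real.

Moreover, if an open interval $I\subset\R$ contains no inflection point, then every hyperplane meets the arc $f|_I$ at most $d-1$ times, counting multiplicities, and for $t_1,\dots,t_d\in I$
\begin{equation}\label{eq:convex}
\bigl|\det(f_i(t_j))\bigr|\ \ge\ \prod_{i<j}\frac{|t_j-t_i|}{j-i}\ \prod_{j=1}^d|W(t_j)|^{1/d}.
\end{equation}
\end{thm}

In particular, a meromorphic function of lower order less than $1$ with only real critical points is real up to a M\"obius transformation. For every $d$ and every $\varepsilon>0$ the theorem fails for some curve with $T(r)\sim\varepsilon r$; see section 4.

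The same formula bounds the growth of a curve by its ramification. Put
\[
\kappa(\lambda)=\frac{\Gamma(1-\lambda/2)^2}{\Gamma(1-\lambda)},\qquad 0\le\lambda<1.
\]

\begin{thm}\label{thm:growth}
Let $f$ be a non-degenerate entire curve.
\begin{enumerate}
\item[(a)] If $\liminf T(r)/r=0$ and $W(0)\ne0$, then for $r\ge1$
\[
T(r)\le\frac1{2\pi}\int_0^{2\pi}N_1\Bigl(\frac r{|1-e^{i\varphi}|}\Bigr)d\varphi+(d-1)\log r+O(1).
\]
\item[(b)] If $f$ is transcendental of lower order $\lambda<1$, then
\[
\limsup_{r\to\infty}\frac{N_1(r)}{T(r)}\ge\kappa(\lambda),
\]
and the Nevanlinna defects of any hyperplanes in general position satisfy $\sum\delta(H)\le d-\kappa(\lambda)$.
\end{enumerate}
\end{thm}

For $d=2$, lower bounds for $N_1/T$ at small order go back to Shea \cite{Sh}, and the sharp defect relation is due to Edrei \cite{Ed2}. The closest work in higher dimension is that of Eremenko and Zhang \cite{EZ} on curves with few inflection points. The idea of using \cite{KP} in value distribution theory, through estimates for spaces of polynomials, is theirs. We claim no novelty for the mere positivity of the upper limit in (b), or for the case of order zero. The kernel in (a) is sharp, and $\kappa(\lambda)$ is asymptotically sharp as $\lambda\to0$ and as $\lambda\to1$. We do not determine the best constant in (b) for intermediate $\lambda$.

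Section 2 collects what we need about curves and quasi-derivations and derives the convex combination formula. Section 3 contains the proofs of both theorems. Section 4 discusses their sharpness and some remaining questions.

\section{Definitions and preliminary results}
\subsection{Entire curves}
For a holomorphic vector function $f=(f_1,\dots,f_d)$ and $t=(t_1,\dots,t_d)$ set
\[
\tau_f(t)=\frac{\det(f_i(t_j))}{\prod_{i<j}(t_j-t_i)},\qquad
w_f(z)=\tau_f(z,\dots,z)=\frac{W(z)}{\prod_{i<j}(j-i)}.
\]
The function $\tau_f$ is a determinant of divided differences. It is therefore holomorphic, and it vanishes at $t$ exactly when some non-trivial linear combination of the $f_i$ vanishes at $t_1,\dots,t_d$, with multiplicities. If no $t_j$ is an inflection point, put
\[
\Phi_f(t)=\frac{\tau_f(t)^d}{w_f(t_1)\cdots w_f(t_d)}.
\]
This number is unchanged when we apply an invertible matrix to $f$ or multiply $f$ by a zero-free holomorphic function. It is continuous under locally uniform convergence of $f$.

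We use three standard facts.
\begin{itemize}
\item[(N1)] \textit{Cartan's second main theorem} \cite{Ca}. For finitely many hyperplanes $H_j$ in general position, with proximity functions $m(r,H_j)$,
\[
\sum_j m(r,H_j)+N_1(r)\le d\,T(r)+O(\log T(2r)+\log r).
\]
\item[(N2)] \textit{P\'olya peaks} \cite{Ed1}. If $T$ has finite lower order $\lambda$, there are $r_k\to\infty$ such that $T(xr_k)\le(1+o(1))x^\lambda T(r_k)$, uniformly for $x$ in compact subsets of $(0,\infty)$.
\item[(N3)] A translation of $z$ preserves the lower order and the condition $\liminf T(r)/r=0$. For transcendental $f$ it changes $T(r)$ and $N_1(r)$ by $o(T(Kr))$, where $K$ is an absolute constant.
\end{itemize}
To see (N3), write either function as $\int\log^+(r/|s|)\,d\varrho(s)+O(\log r)$, where $\varrho$ is a positive measure with $\varrho(|s|\le2r)=O(T(Kr)+\log r)$. For large $r$ and large $|s|$, a translation changes the integrand by $O(1/|s|)$, and does not change it at all if $|s|>2r$.

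\subsection{Quasi-derivations of central elements}
The \textit{matrix quasi-derivation} $\hat D\colon U\mathfrak{gl}_d\to M_d(U\mathfrak{gl}_d)$ of \cite{GPS,IS} is determined, up to a transposition of indices, by $\hat D1=0$, by $\hat Dx=x\in M_d(\C)$ for $x\in\mathfrak{gl}_d$, and by the twisted Leibniz rule
\[
\hat D(ab)=\hat Da\;b+a\,\hat Db+\hat Da\,\hat Db .
\]
Regard $U\mathfrak{gl}_d$ as the algebra of distributions on $GL_d$ supported at $1$. Its center consists of the conjugation-invariant ones. Then $\hat D$ is multiplication by the matrix function $\gamma\mapsto\gamma-1$, because the Leibniz rule is the identity
\[
\gamma\gamma'-1=(\gamma-1)+(\gamma'-1)+(\gamma-1)(\gamma'-1).
\]

Fix $z_1,\dots,z_n\in\C$. Let $\hat D_i$ be a copy of $\hat D$ whose matrix indices belong to the $i$-th factor of $(\C^d)^{\otimes n}$, and let $\epsilon$ be the counit. For $a\in U\mathfrak{gl}_d$ we get the operator
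\[
\mathcal H(a)=\epsilon\bigl((z_1+\hat D_1)\cdots(z_n+\hat D_n)\,a\bigr)=\Bigl\langle a,\ \bigotimes_{i=1}^n(z_i+\gamma-1)\Bigr\rangle
\]
on $(\C^d)^{\otimes n}$. As in \cite{IS}, we take $a$ central. Identify $t\in\C^d$ with $\diag(t_1,\dots,t_d)$, and let $du$ be the Haar probability measure on the unitary group $U(d)$. Each homogeneous component in $t$ of the functional
\[
a_t\colon\ \phi\mapsto\int_{U(d)}\phi(1+utu^{-1})\,du
\]
is a central element of $U\mathfrak{gl}_d$. The corresponding generating series of iterated quasi-derivations is
\begin{equation}\label{eq:H}
H(t)=\mathcal H(a_t)=\int_{U(d)}\bigotimes_{i=1}^n(z_i+utu^{-1})\,du .
\end{equation}

For a partition $\mu$, let $\chi^\mu$ be the irreducible character of the symmetric group and $S_\mu$ the Schur polynomial. Put $(d)_\mu=\prod_{(i,j)\in\mu}(d+j-i)$, and define
\[
\beta^\mu=\sum_{\substack{X\subset\{1,\dots,n\}\\|X|=|\mu|}}\ \prod_{i\notin X}z_i\sum_{\sigma\in\mathfrak S_X}\chi^\mu(\sigma)\,\sigma\ \in\ \C[\mathfrak S_n].
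\]
The group $\mathfrak S_n$ acts on $(\C^d)^{\otimes n}$ by permuting the factors.

\begin{Lem}\label{lem:expand}
We have $H(t)=\sum_\mu\frac{S_\mu(t)}{(d)_\mu}\,\beta^\mu$, summed over partitions with at most $d$ parts.
\end{Lem}
\begin{proof}
Let $|\mu|=k$. The irreducible $GL_d$-module of type $\mu$ has dimension $\chi^\mu(1)(d)_\mu/k!$. The projector onto its isotypic component in $(\C^d)^{\otimes k}$ is $\frac{\chi^\mu(1)}{k!}\sum_\sigma\chi^\mu(\sigma)\sigma$. By Schur's lemma,
\[
\int_{U(d)}(utu^{-1})^{\otimes k}\,du=\sum_{|\mu|=k}\frac{S_\mu(t)}{(d)_\mu}\sum_{\sigma\in\mathfrak S_k}\chi^\mu(\sigma)\sigma .
\]
Now expand the tensor product in \eqref{eq:H}.
\end{proof}

The $\beta^\mu$ are the operators of Karp and Purbhoo. They were obtained earlier from iterated matrix derivatives in \cite{ALTZ}, and the two constructions were identified in \cite{KMT}. We quote their commutativity, which is the counterpart of the main theorem of \cite{IS}, together with their spectrum.

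Let $p_1,\dots,p_d$ be polynomials of degrees $\nu_j+d-j$, where $\nu$ is a partition of $n$. Let $\Delta^\mu$ be the minor of the matrix $(p_j^{(l)}(0))_{j,l}$ formed by the columns $l=\mu_d,\mu_{d-1}+1,\dots,\mu_1+d-1$.

\begin{thm}[{\cite[Theorem 1.3 (i), (v)]{KP}}]\label{thm:KP}
The $\beta^\mu$ commute. If the Wronskian of $p_1,\dots,p_d$ is proportional to $\prod_i(z+z_i)$, then the Specht module of type $\nu$ contains a common eigenvector of the $\beta^\mu$ whose eigenvalues equal the $\Delta^\mu$, up to one common non-zero factor.
\end{thm}

Here the $z_i$ are arbitrary complex numbers, not necessarily distinct.

\subsection{The convex combination formula}
\begin{prop}\label{prop:colour}
Let $p=(p_1,\dots,p_d)$ be polynomials with $w_p(0)\ne0$, and let $s_1,\dots,s_n$ be the zeros of $w_p$. There is a random map $c\colon\{1,\dots,n\}\to\{1,\dots,d\}$, with each $c(i)$ uniformly distributed, such that for all $t\in\C^d$
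\begin{equation}\label{eq:colour}
\frac{\tau_p(t)}{\tau_p(0)}=\E\prod_{i=1}^n\Bigl(1-\frac{t_{c(i)}}{s_i}\Bigr).
\end{equation}
\end{prop}
\begin{proof}
A change of basis does not affect the left side, so we may assume that the degrees are as above. Put $z_i=-s_i$. The Cauchy--Binet formula and the identity $\prod_j(\mu_j+d-j)!=(d)_\mu\prod_j(d-j)!$ give
\[
\frac{\tau_p(t)}{\tau_p(0)}=\sum_\mu\frac{S_\mu(t)}{(d)_\mu}\,\frac{\Delta^\mu}{\Delta^\varnothing}.
\]
Since $\nu$ has at most $d$ parts, its Specht module occurs in $(\C^d)^{\otimes n}$. Let $v\in(\C^d)^{\otimes n}$ be a unit eigenvector supplied by theorem \ref{thm:KP}. As $\beta^\varnothing=\prod z_i$, lemma \ref{lem:expand} gives
\[
H(t)v=z_1\cdots z_n\,\frac{\tau_p(t)}{\tau_p(0)}\,v .
\]
Take the Hermitian product with $v$ and use \eqref{eq:H}. The operator $\bigotimes_i(1-t/s_i)$ is diagonal in the basis $e_c=e_{c(1)}\otimes\dots\otimes e_{c(n)}$. Hence \eqref{eq:colour} holds with
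\[
\mathrm{Prob}(c)=\int_{U(d)}\bigl|\langle v,u^{\otimes n}e_c\rangle\bigr|^2du .
\]
These numbers are non-negative and add up to $1$. They are invariant under permutations of $\{1,\dots,d\}$, because permutation matrices are unitary. So each $c(i)$ is uniform.
\end{proof}

\section{Proof of theorems \ref{thm:real} and \ref{thm:growth}}
We first draw two estimates for rational curves from \eqref{eq:colour}. We then approximate an entire curve by rational ones that have exactly the same inflection points in a large disc. Throughout, $C$ denotes constants that depend only on $d$, and $C_f$ denotes constants that may also depend on the curve.

\subsection{Rational curves}
In this subsection $p$ and $s_1,\dots,s_n$ are as in proposition \ref{prop:colour}.

\begin{Lem}\label{lem:arg}
Suppose that no $t_j$ is a zero of $w_p$ and that
\[
\eta=\sum_{i=1}^n\max_j\bigl|\arg(1-t_j/s_i)\bigr|<\frac\pi2 .
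\]
Then $|\arg\Phi_p(t)|\le2d\eta$ and $|\Phi_p(t)|\ge\cos^d\eta$.
\end{Lem}
\begin{proof}
Let $X$ be the random product in \eqref{eq:colour}. It lies in the convex sector $|\arg|\le\eta$. So does $\E X$, and so does each $w_p(t_j)/w_p(0)=\prod_i(1-t_j/s_i)$. This gives the first claim. For the second, Jensen's inequality and the uniformity of $c(i)$ give
\[
\frac{|\E X|}{\cos\eta}\ge\E|X|\ge\exp\E\log|X|=\prod_{j}\prod_i|1-t_j/s_i|^{1/d}=\prod_j\Bigl|\frac{w_p(t_j)}{w_p(0)}\Bigr|^{1/d}.\qedhere
\]
\end{proof}

\begin{Lem}\label{lem:size}
Let $0<\varepsilon\le1$ satisfy $\varepsilon\sum_i|s_i|^{-1}\le1/4$, and put $x_k=k\varepsilon/d$ for $k=1,\dots,d$. Then $|w_p(x_k)|\le2|w_p(0)|$, and for $|z|\ge1$
\[
\|p(z)\|\le C\Bigl(\frac{|z|}\varepsilon\Bigr)^{d-1}\max_k\|p(x_k)\|\ \prod_{i=1}^n\max\{1,|1-z/s_i|\}.
\]
\end{Lem}
\begin{proof}
If all $|t_j|\le\varepsilon$, then every product in \eqref{eq:colour} differs from $1$ by at most $e^{1/4}-1<1/2$. This proves the first claim, and also gives $|\tau_p(x)|\ge|\tau_p(0)|/2$ for $x=(x_1,\dots,x_d)$.

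Let $x^{(k)}$ be obtained from $x$ by replacing $x_k$ with $z$. By \eqref{eq:colour},
\[
\Bigl|\frac{\tau_p(x^{(k)})}{\tau_p(0)}\Bigr|\le\prod_i\max\Bigl\{1+\frac\varepsilon{|s_i|},\Bigl|1-\frac z{s_i}\Bigr|\Bigr\}\le e^{1/4}\prod_i\max\Bigl\{1,\Bigl|1-\frac z{s_i}\Bigr|\Bigr\}.
\]
It remains to insert these bounds into Cramer's rule,
\[
p(z)=\sum_{k=1}^d\frac{\tau_p(x^{(k)})}{\tau_p(x)}\prod_{j\ne k}\frac{z-x_j}{x_k-x_j}\ p(x_k).\qedhere
\]
\end{proof}

\subsection{Approximation with prescribed inflection points}
\begin{prop}\label{prop:approx}
Let $h$ be an entire curve and let $f_j=e^{a_jz}h_j$. Assume that $w_f(0)\neq0$, and put $M=T(R,h)+\log R$. For every large $R$ there are a zero-free holomorphic function $g$ on $|z|<R$ and polynomials $p_1,\dots,p_d$ of degree at most $CM$ with the following properties.
\begin{enumerate}
\item[(i)] The Wronskians of $(e^{a_jz}p_j)_j$ and of $f$ have the same zeros in $|z|\le R/16$, with the same multiplicities.
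\item[(ii)] $\|p(z)-g(z)h(z)\|\le|g(0)|\,(16|z|/R)^M$ for $|z|\le R/16$.
\item[(iii)] $p/g\to h$ locally uniformly as $R\to\infty$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $g$ so that $-\log|g|$ is the Poisson integral of $\log\|h\|$ over the circle $|z|=R$. Since $\log\|h\|$ is subharmonic, $\|gh\|\le1$ in the disc. Also
\[
|g(0)|=e^{-T(R,h)}/\|h(0)\|\ge e^{-2M}
\]
for large $R$. Put $F(\zeta)=g(R\zeta)h(R\zeta)$. For a vector function $G$ write
\[
\mathcal W[G]=\det\bigl((\partial_\zeta+Ra_j)^{k-1}G_j\bigr)_{j,k}.
\]
This is the Wronskian of the functions $e^{Ra_j\zeta}G_j$, divided by $e^{R\zeta\sum a_j}$. Since $R\le e^M$, Cauchy's estimates show that
\begin{equation}\label{eq:cauchy}
\|G\|\le4\ \text{ on }|\zeta|\le\tfrac12\quad\Longrightarrow\quad|\mathcal W[G]|\le e^{CM}\ \text{ on }|\zeta|\le\tfrac14 .
\end{equation}
Moreover, $|\mathcal W[F](0)|=|g(0)|^dR^{d(d-1)/2}|W(0)|\ge e^{-CM}$.

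Let $B$ be the monic polynomial whose zeros are those of $\mathcal W[F]$ in $|\zeta|\le1/8$. By Jensen's formula its degree $q$ is at most $CM$. On $|\zeta|=1/4$ we have $|B|\ge8^{-q}$, and $|B(0)|\le1$. So the quotient $\mathcal W[F]/B$ is at most $e^{CM}$ in modulus on $|\zeta|\le1/4$, and at least $e^{-CM}$ at the origin. It has no zeros in $|\zeta|\le1/8$. By Harnack's inequality,
\begin{equation}\label{eq:lower}
|\mathcal W[F]/B|\ge e^{-CM}\quad\text{for }|\zeta|\le1/16 .
\end{equation}

Let $N\ge d$ be an integer to be chosen, and put $\Omega=\zeta^NB^d$. Let $P$ be the Hermite interpolation polynomial of $F$ at the zeros of $\Omega$. Then $\deg P<N+dq$ and
\[
F(\zeta)-P(\zeta)=\frac1{2\pi i}\oint_{|\xi|=3/4}\frac{\Omega(\zeta)}{\Omega(\xi)}\,\frac{F(\xi)\,d\xi}{\xi-\zeta}.
\]
For $|\zeta|\le1/2$, $|\xi|=3/4$ and any zero $\sigma$ of $\Omega$, we have $|\zeta-\sigma|\le5/8\le|\xi-\sigma|$. Hence $\|F-P\|\le3$ on $|\zeta|\le1/2$, whatever $N$ is. In particular \eqref{eq:cauchy} applies to $P$, and Schwarz's lemma gives
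\begin{equation}\label{eq:close}
\|F(\zeta)-P(\zeta)\|\le3\,|2\zeta|^N\quad\text{for }|\zeta|\le1/2 .
\end{equation}

The derivatives of $F-P$ of orders $0,\dots,d-1$ are divisible by $\zeta^{N-d+1}B$. The same is therefore true of $\mathcal W[P]-\mathcal W[F]$. By \eqref{eq:cauchy} and the maximum principle,
\begin{equation}\label{eq:upper}
\bigl|(\mathcal W[P]-\mathcal W[F])/B\bigr|\le e^{CM}|4\zeta|^{N-d+1}\quad\text{for }|\zeta|\le1/4 .
\end{equation}
The constants in \eqref{eq:lower} and \eqref{eq:upper} do not depend on $N$. Take $N=\lceil C'M\rceil$ with $C'$ large, depending only on $d$. Then on $|\zeta|\le1/16$ the right side of \eqref{eq:upper} is smaller than that of \eqref{eq:lower}. So $\mathcal W[P]/B$ has no zeros there, and $p(z)=P(z/R)$ satisfies (i). Property (ii) follows from \eqref{eq:close} and $|g(0)|\ge e^{-2M}$, again for $C'$ large.

To prove (iii), fix $\rho>0$. On $|z|\le2\rho$ we have $\log|g|\le-\log\|h\|\le A$, where $A$ does not depend on $R$. Harnack's inequality for $A-\log|g|$ gives, on $|z|\le\rho$,
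\[
|g(0)/g(z)|\le e^{2A}|g(0)|^{-2}\le e^{2A+4M}.
\]
By (ii), $\|p/g-h\|\le e^{2A}(16e^4\rho/R)^M$ on this disc, and this tends to $0$.
\end{proof}

\subsection{Proof of theorem \ref{thm:real}}
Let $I$ be an open interval without inflection points. By (N3) we may assume that $0\in I$. Fix $t\in I^d$. We claim that
\begin{equation}\label{eq:phi}
\Phi_f(t)\ \text{ is real, and }\ \Phi_f(t)\ge1 .
\end{equation}

Let $J\subset I$ be the smallest closed interval containing $0,t_1,\dots,t_d$. For $s\notin J$ put $\alpha(s)=\max_j|\arg(1-t_j/s)|$. This function is continuous, vanishes for real $s$, and is $O(1/|s|)$ at infinity.

Take a large $R$, let $p$ be given by proposition \ref{prop:approx}, and put $Q=(e^{a_jz}p_j)_j$. The Wronskian of $Q$ is $e^{z\sum a_j}q(z)$, where $q$ is a polynomial of degree at most $CM$. By (i), the zeros of $q$ in $|z|\le R/16$ are real and lie outside $I$. Therefore
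\[
\eta_R:=\sum_{q(s)=0}\alpha(s)=O(M/R).
\]
By hypothesis, $\eta_R\to0$ along some sequence $R\to\infty$. From now on $R$ belongs to this sequence and $\eta_R<\pi/2$.

To apply lemma \ref{lem:arg} we remove the exponentials. For integers $L\to\infty$ put $Q_L=((1+a_jz/L)^Lp_j)_j$, so that $Q_L\to Q$ locally uniformly. The Wronskian of $Q_L$ equals
\[
\prod_j(1+a_jz/L)^{L-d+1}\cdot q_L(z),
\]
where $q_L$ is a polynomial of degree at most $\sum_j\deg p_j+d(d-1)$, and $q_L\to q$. By Hurwitz's theorem, the zeros of $q_L$ converge to those of $q$, apart from boundedly many that tend to infinity. The remaining zeros $-L/a_j$ are real, and lie outside $J$ for large $L$. So the number $\eta$ of lemma \ref{lem:arg}, computed for $Q_L$, tends to $\eta_R$. In the limit we obtain
\[
|\arg\Phi_Q(t)|\le2d\eta_R,\qquad|\Phi_Q(t)|\ge\cos^d\eta_R .
\]
By (iii), $\Phi_Q(t)=\Phi_{Q/g}(t)\to\Phi_f(t)$ as $R\to\infty$. This proves \eqref{eq:phi}.

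Inequality \eqref{eq:convex} is a restatement of $|\Phi_f(t)|\ge1$. Since $\tau_f$ has no zeros on $I^d$, no hyperplane meets the arc $d$ times.

It remains to deduce reality. Near $I$ multiply $f$ by a branch of $w_f^{-1/d}$, so that $w_f\equiv1$. Then $\tau_f^{\,d}=\Phi_f\ge1$ on the connected set $I^d$, and $\tau_f=1$ on its diagonal. Hence $\tau_f$ is real and positive on $I^d$. Choose distinct $x_1,\dots,x_d\in I$. The vectors $f(x_k)$ form a basis of $\C^d$, and by Cramer's rule the coordinates of $f(z)$ in this basis are real for $z\in I$. In these coordinates the holomorphic curves $f(z)$ and $\overline{f(\bar z)}$ agree on $I$, hence everywhere. Thus $f$ is real. \qed

\subsection{Proof of theorem \ref{thm:growth}}
Put
\[
\psi(x)=\frac1{2\pi}\int_0^{2\pi}\log^+|1-xe^{i\theta}|\,d\theta,
\]
so that $\psi(x)\le x$. Write $\log^+|1-z|$ as the mean of $\log|1-e^{i\varphi}-z|$ over $\varphi$, and use Jensen's formula in $z$. Since $\log|1-e^{i\varphi}|$ has mean zero, we get
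\begin{equation}\label{eq:psi}
\psi(x)=\frac1{2\pi}\int_0^{2\pi}\log^+\frac x{|1-e^{i\varphi}|}\,d\varphi .
\end{equation}

Assume that $W(0)\ne0$, and fix $\varepsilon_0\in(0,1]$ such that $W$ has no zeros in $|z|\le\varepsilon_0$. Apply proposition \ref{prop:approx} with $h=f$ and all $a_j=0$. Let $s_1,\dots,s_n$ be the zeros of $w_p$, so that $n\le CM$. Define $\varepsilon$ by
\[
\varepsilon^{-1}=\varepsilon_0^{-1}+4\sum_i|s_i|^{-1},
\]
and let $x_k$ be as in lemma \ref{lem:size}.

We have $w_p=g^dw_{p/g}$, and $w_{p/g}\to w_f$ uniformly on $|z|\le\varepsilon_0$. So the first claim of lemma \ref{lem:size} gives $|g(x_k)|\le C_f|g(0)|$. By (iii), $\|p(x_k)\|\le C_f|g(0)|$. The second claim of the lemma and (ii) now give, for $1\le|z|\le R/16$,
\[
\|g(z)f(z)\|\le C_f\,|g(0)|\,(|z|/\varepsilon)^{d-1}\prod_i\max\{1,|1-z/s_i|\}.
\]
Take logarithms and average over $|z|=r$. As $\log|g|$ is harmonic,
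\[
T(r)\le\sum_i\psi(r/|s_i|)+(d-1)\log(r/\varepsilon)+C_f .
\]
By (i), for all $x>0$,
\[
\sum_i\log^+\frac x{|s_i|}\le N_1\Bigl(\min\Bigl\{x,\frac R{16}\Bigr\}\Bigr)+n\log^+\frac{16x}R .
\]
Combining this with \eqref{eq:psi} and $n\,\psi(16r/R)\le CMr/R$, we obtain, for large $R$ and $1\le r\le R/16$,
\begin{equation}\label{eq:local}
T(r)\le\frac1{2\pi}\int_0^{2\pi}N_1\Bigl(\min\Bigl\{\frac r{|1-e^{i\varphi}|},\frac R{16}\Bigr\}\Bigr)d\varphi+C\,\frac{Mr}R+(d-1)\log\frac r\varepsilon+C_f .
\end{equation}

\textit{Part (a).} By \eqref{eq:psi}, the integral in (a) equals $\sum_s\psi(r/|s|)$, summed over the inflection points. Since $\psi(x)\sim x/\pi$ as $x\to0$, it is infinite unless $\sum_s|s|^{-1}<\infty$, so we assume that this series converges. Then
\[
\varepsilon^{-1}\le\varepsilon_0^{-1}+4\sum_s|s|^{-1}+CM/R .
\]
Fix $r$, and let $R\to\infty$ in \eqref{eq:local} along a sequence on which $M/R\to0$. This gives (a).

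\textit{Part (b).} It suffices to show that an estimate
\begin{equation}\label{eq:hyp}
N_1(r)\le b\,T(r)+o(T(Kr)),\qquad\text{with constants }b\ge0,\ K\ge1,
\end{equation}
forces $b\ge\kappa(\lambda)$. Indeed, \eqref{eq:hyp} holds with $b=\limsup N_1/T$. By (N1) it also holds with $b=d-\sum\delta(H_j)$ for any finite family in general position. By (N3) we may assume that $W(0)\ne0$.

Fix $A\ge16$, and apply \eqref{eq:local} with $r=r_k$ and $R=Ar_k$, where $r_k$ are the peaks from (N2). Since $f$ is transcendental, $\log r_k=o(T(r_k))$, so
\[
M\le(A^\lambda+o(1))T(r_k).
\]
Since $\varepsilon^{-1}\le C_fM$, the last two terms of \eqref{eq:local} are $o(T(r_k))$. By \eqref{eq:hyp} and (N2),
\[
N_1(xr_k)\le(b+o(1))x^\lambda T(r_k)\quad\text{uniformly for }1/2\le x\le A/16 .
\]
Divide \eqref{eq:local} by $T(r_k)$ and let $k\to\infty$. This gives
\[
1\le\frac b{2\pi}\int_0^{2\pi}|1-e^{i\varphi}|^{-\lambda}d\varphi+CA^{\lambda-1}=\frac b{\kappa(\lambda)}+CA^{\lambda-1},
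\]
where the integral is evaluated by the beta function. Letting $A\to\infty$ completes the proof. \qed

\section{Concluding remarks and observations}
We begin with the growth condition in theorem \ref{thm:real}. For $b\neq0$ the curve
\[
f=(1:z:\dots:z^{d-2}:e^{bz})
\]
has no inflection points, and $T(r)=|b|r/\pi+O(\log r)$. Here $\tau_f(t)$ is the divided difference of $e^{bz}$ at $t_1,\dots,t_d$. For $\sum t_j=0$ this gives
\[
\Phi_f(t)=1+\frac{b^2}{2(d+1)}\sum_jt_j^2+O(|t|^3).
\]
A real curve has real $\Phi$ at real arguments, so $f$ is not real when $b^2\notin\R$. Since $|b|$ is arbitrary, the condition $\liminf T(r)/r=0$ cannot be replaced by any positive bound.

Next consider theorem \ref{thm:growth}. Take $f=(1:z:\dots:z^{d-2}:y)$, where $y$ is a canonical product of order less than $1$ with positive zeros. The inflection points are the zeros of $y^{(d-1)}$, and the zeros of successive derivatives of $y$ interlace. So up to $O(\log r)$, the functions $T(r)$ and $N_1(r)$ are the characteristic of $y$ and the counting function of its zeros.

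For $y=\prod_j(1-z/\rho_j)^{k_j}$, with $k_j=\lceil\sqrt{\rho_j}\,\rceil$ and $\rho_j$ increasing fast enough, both sides of (a) are asymptotic to $k_j\psi(x)$ at $r=x\rho_j$, for every fixed $x>0$. Thus the kernel in (a) is sharp.

For the Lindel\"of function $y=\prod_j(1-z/j^{1/\lambda})$, the ratio $N_1/T$ tends to $1$ if $\lambda\le1/2$ and to $\sin\pi\lambda$ if $\lambda\ge1/2$; see \cite{GO}. On the other hand,
\[
\kappa(\lambda)=1-\frac{\pi^2}{24}\lambda^2+O(\lambda^3)\quad(\lambda\to0),\qquad
\kappa(\lambda)\sim\sin\pi\lambda\quad(\lambda\to1).
\]
Our argument does not decide whether the Lindel\"of curves are extremal for each $\lambda$.

Finally, the rational curves with a given set of distinct real inflection points are counted by standard Young tableaux. It would be interesting to know whether the curves of theorem \ref{thm:real} with a given infinite sequence of inflection points are classified by infinite tableaux with at most $d$ rows.

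\end{document}
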